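\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Pic}{{\rm Pic}}

\title{Zero-cycles on separably rationally connected\\ varieties over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $K$ be the function field of a smooth projective geometrically connected curve $B$ over a finite field $\mathbb{F}_q$ of characteristic $p$. Let $V$ be a smooth projective geometrically integral variety over $K$. The reciprocity law for $\Br\,K$ gives a complex
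\begin{equation}\label{complex}
CH_0(V)\rightarrow\prod_v CH_0(V_{K_v})\rightarrow \Hom(\Br\,V,\mathbb{Q}/\ZZ),
\end{equation}
where $v$ runs over the places of $K$. We are concerned with the case where $V_{\overline K}$ is separably rationally connected (SRC), that is, contains a very free rational curve. The conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (cf. \cite{cts}, \cite{katosaito}) can then be stated without completing the Chow groups.

\begin{conj}\label{conjE} If $V$ is SRC, the complex (\ref{complex}) is exact.
\end{conj}

In particular, the Brauer--Manin obstruction should be the only obstruction to the existence of a zero-cycle of degree $1$. A weaker form, for a prime $l\neq p$, is \cite[Conjecture 2.2]{ct}. It asks that a family $(z_v)$ orthogonal to the $l$-primary part of $\Br\,V$ have, for each $\nu$, the same local cohomology classes modulo $l^\nu$ as some global zero-cycle.

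When $V$ has a projective model over $B$ whose total space is smooth, this weaker form follows from the integral Tate conjecture for $1$-cycles on that model (cf. \cite{saito}, \cite{ct}). Tian \cite{tian} proved it in this way for geometrically rational surfaces, using the work \cite{kollartian} of Koll\'ar and Tian. In arbitrary dimension there is the following recent result, in which $A_1(X)$ denotes the group of $1$-cycles modulo algebraic equivalence.

\begin{theo}\label{theoTX} (Tian--Xu \cite{tianxu})
1) Let $X$ be smooth, projective and SRC over an algebraically closed field in which $n$ is invertible. Taking degrees on curves gives an isomorphism $H^2(X,\mu_n)\cong\Hom(A_1(X),\ZZ/n)$. Over $\mathbb{C}$, one has $A_1(X)=H_2(X,\ZZ)$.

2) If $V$ is SRC and has a flat projective model over $B$ with smooth total space, the cohomological form of the conjecture holds for $V$ at every prime $l\neq p$.
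\end{theo}

Part 1) combines Theorems 1.6 and 1.7 and Corollary 1.8 of \cite{tianxu}; injectivity is stated there for $n$ prime, and follows in general by d\'evissage. Part 2) is their Theorem 1.4. It leaves three things open. The existence of the model is a case of resolution of singularities in characteristic $p$, the conclusion concerns cohomology classes rather than Chow groups, and the prime $p$ is excluded.

We remove the first two restrictions for all SRC varieties. We remove the third under the following condition:
\[
(H_p)\qquad A_1(V_{\overline K})\otimes\ZZ_{(p)}\rightarrow\Hom(\Pic\,V_{\overline K},\ZZ_{(p)})\ \mbox{ is bijective.}
\]
In the next two theorems, $V$ is SRC and $\LL$ is a nonempty set of primes. {\it If $p\in\LL$, we assume $(H_p)$.} An integer is prime to $\LL$ if no element of $\LL$ divides it.

\begin{theo}\label{theocycles} Let $(z_v)\in\prod_vCH_0(V_{K_v})$ be orthogonal to the $l$-primary part of $\Br\,V$ for every $l\in\LL$. Then there are an integer $r\geq1$ prime to $\LL$ and a class $z\in CH_0(V)$ such that $z=rz_v$ in $CH_0(V_{K_v})$ for all $v$.
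\end{theo}

\begin{coro}\label{coro} 1) Conjecture 2.2 of \cite{ct} holds for every SRC variety $V$ and every $l\neq p$. The homology of (\ref{complex}) is a $p$-primary torsion group.

2) Conjecture \ref{conjE} holds if $V$ satisfies $(H_p)$. This is the case if $V_{\overline K}$ lifts to a smooth projective variety in characteristic $0$ whose geometric cohomology $H^3_{et}(-,\ZZ_p)$ is torsion free. In particular, Conjecture \ref{conjE} holds for all smooth SRC complete intersections in projective space.
\end{coro}

The $p$-primary part of Conjecture \ref{conjE} remains open when $(H_p)$ fails. Theorem \ref{theocycles} will be deduced from a statement on rational points. Put $K_m=K\mathbb{F}_{q^m}$, and measure distances by means of a projective embedding of $V$.

\begin{theo}\label{theopoints} Let $(x_v)\in\prod_vV(K_v)$ be orthogonal to the $l$-primary part of $\Br\,V$ for every $l\in\LL$. Let $S$ be a finite set of places and let $N\geq1$. There is an integer $r\geq1$ prime to $\LL$ with the following property. For every large enough multiple $m$ of $r$, some point of $V(K_m)$ agrees with $x_v$ to order $N$ at every place above every $v\in S$.
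\end{theo}

If $\LL$ is the set of all primes, then $r=1$, and all large constant extensions are allowed.

Let us describe the proof. By the Lang--Weil estimates, we need an irreducible family of sections over $\overline{\mathbb{F}}_q$ which has the prescribed jets and is stable under Frobenius. Such sections avoid the singularities of a model, so no resolution is needed. We show that two of them become deformation equivalent after rational curves in smooth fibres are attached (Theorem \ref{theoconn}). We then show that the effect of attaching a rational curve depends only on its algebraic equivalence class (Proposition \ref{propalg}). The obstruction to Frobenius invariance therefore comes from $A_1(V_{\overline K})$, and Theorem \ref{theoTX}, 1) allows us to test it with Brauer classes.

The basic tool is the smoothing of combs, in the form given in \cite{GHS}. Its use to produce Galois invariant families comes from \cite{kollarlocal}, \cite{kollarszabo} and \cite{kollartian}. The degeneration of a multisection in a pencil is due to de Jong and Starr \cite{dejongstarr}, and the passage from points to zero-cycles follows an idea of Liang \cite{liang}. Weak approximation over $\overline{\mathbb{F}}_p(B)$ occurs as an intermediate step, and we make no claim of priority for it. We refer to \cite{wu} for the real and complex cases; work of Starr and Tian on the SRC case is also reported there.

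\section{Stable components of the space of sections}\label{seccombs}
In Sections \ref{seccombs}--\ref{secalg} the ground field $k$ is algebraically closed. Let $B$ be a smooth projective connected curve over $k$, let $K=k(B)$, let $S\subset B$ be a finite set and let $U=B\setminus S$. Let $V$ be a smooth projective SRC variety of dimension $d\geq1$ over $K$.

By a {\it model} we mean an open subscheme $\X$, smooth over $B$, of a closed subscheme $\overline\X\subset\PP^n_B$ with generic fibre $V$, such that $\X_U=\overline\X_U$ has SRC fibres. We write $T$ for the relative tangent bundle of $\X$. Given points $x_b\in V(K_b)$, $b\in S$, one gets a model by repeatedly blowing up their reductions and keeping only the smooth part of the last exceptional divisors (cf. \cite[Chapter 3]{blr}). With enough blow-ups, the fibres over $S$ are affine spaces, and the local sections form an arbitrarily small neighbourhood of $x_b$.

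A {\it tree} is a map from a connected nodal curve of genus $0$ to a fibre of $\X_U$. A {\it comb} is a map $f:C\rightarrow\X$ consisting of a section, called the handle, with finitely many trees attached. Trees and combs form algebraic stacks locally of finite type over $k$.

Let $\Delta$ be a nonempty finite set of smooth points of $C$ lying on the handle. A first order deformation of $C\rightarrow B$ gives an element of $H^1(C,f^*T(-\Delta))$, the obstruction to extending $f$ with fixed values on $\Delta$. We call $f$ {\it $\Delta$-good} if these obstructions fill $H^1$, and still do so when any one node is required to persist. We call $f$ {\it good} if it is $\Delta$-good for some $\Delta$. Good trees are defined in the same way, with $\Delta$ a marked point. We use the following standard facts (cf. \cite[\S2.1]{GHS}, \cite[II.7, IV.3]{kollarbook}).

a) Goodness is an open condition, and the stacks are smooth at good points. The general deformation of a $\Delta$-good comb is a section $\sigma$ with $H^1(B,\sigma^*T(-\Delta))=0$. A $\Delta$-good tree deforms, with fixed value on $\Delta$, to a free rational curve.

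b) Attaching a free rational curve at a smooth point outside $\Delta$ preserves $\Delta$-goodness.

c) Any comb or tree becomes $\Delta$-good after finitely many very free curves are attached, at points avoiding a given finite set. Indeed, smoothing the node of a curve attached at $y$ with tangent vector $\xi$ has as obstruction the coboundary of a simple pole at $y$ with residue $\xi$. These classes span $H^1$ by Serre duality.

We also need the following lemma, which is essentially due to Koll\'ar (cf. \cite{kollarlocal}, \cite{kollarpi}).

\begin{lemm}\label{lelinks} Let $V$ be smooth, projective and SRC over any field $K$. There are a geometrically irreducible component $W$ of the scheme of very free maps $\PP^1\rightarrow V$ and a dense open set $V_0\subset V$ such that:

1) The smooth map $W\rightarrow V\times V$, $w\mapsto(w(0),w(1))$, has geometrically irreducible generic fibre.

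2) For every complete discretely valued field $L\supset K$, each point of $V_0(L)$ is of the form $w(0)$ with $w\in W(L)$.
\end{lemm}
{\bf Proof.} Let $x\in V(K')$ be the generic point, where $K'=K(V)$. By \cite[Proposition 3.2]{tianxu}, some component of the scheme of very free maps over $\overline{K'}$ based at $x$ has an endpoint map with geometrically irreducible generic fibre. Choose a member defined over a finite separable extension $K'(a)$, with $a\neq0$. Attach its conjugates to the constant map $\PP^1\rightarrow x$ at the conjugates of $a$.

The source of this map is the special fibre of the blow-up of $\PP^1\times\mathbb{A}^1$ at $(a,0)$. The map is a $K'$-point at which the relative scheme of maps sending $0$ to $x$ is smooth over $\mathbb{A}^1$. Its smoothings thus lie in a geometrically irreducible component defined over $K'$, which we spread out to $W$. Property 1) for these smoothings is shown in the proof of \cite[Lemma 3.1]{tianxu}. For 2), spread out the $K'$-point over an open set $V_0$ and apply the implicit function theorem. \cqfd

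Let $\mathcal{R}$ be the set of components of the scheme of free maps from $\PP^1$ to the fibres of $\X_U$. Each of them is smooth over $\X_U$ by evaluation at $0$. The set $\mathcal{R}$ contains the component $Z_0$ of constant maps and the component extending $W$. The very free members of the latter will be called {\it links}. Let $\mathcal{S}$ be the set of irreducible components of the scheme of sections of $\X$ whose general member is good. A good comb determines an element of $\mathcal{S}$.

Let $\Sigma\in\mathcal{S}$ and $Z\in\mathcal{R}$. Consider the combs formed by a section $\sigma\in\Sigma$, a link $w$ with $w(0)=\sigma(b)$, where $H^1(\sigma^*T(-b))=0$, and a member of $Z$ attached at $w(1)$. They are good, and they form an irreducible family by Lemma \ref{lelinks}, 1). They thus determine an element $Z\cdot\Sigma$ of $\mathcal{S}$.

The operators $Z$ commute. Let $\Pi$ be the set obtained from $\mathcal{S}$ by inverting them, and let $G$ be the abelian group of permutations of $\Pi$ which they generate. We write its action additively. By definition, $\Sigma$ and $\Sigma'$ have the same image in $\Pi$ if and only if
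\begin{equation}\label{eqloc}
Z_1\cdots Z_s\cdot\Sigma=Z_1\cdots Z_s\cdot\Sigma'\quad\mbox{for some }Z_1,\ldots,Z_s\in\mathcal{R}.
\end{equation}

\begin{prop}\label{propclass} There are locally constant functions $C\mapsto[C]\in\Pi$ on combs and $D\mapsto[D]\in G$ on trees with the following properties.

1) The class of a good comb is its component. The class of a member of $Z\in\mathcal{R}$ is $Z-Z_0$, and these classes generate $G$.

2) One has $[C\cup D]=[C]+[D]$ and $[D\cup D']=[D]+[D']$.

3) Suppose two sections have the same class in $\Pi/G$, and let $\Delta$ be given. After trees with free components are attached, they become $\Delta$-good combs of the same component.
\end{prop}
{\bf Proof.} Attach a member $\rho$ of $Z$ to a good comb of component $\Sigma$, and let $\Sigma'$ be the resulting component. We claim that
\begin{equation}\label{eqattach}
Z_0\cdot\Sigma'=Z\cdot\Sigma.
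\end{equation}
As a free curve follows any deformation of its attaching point, we may assume that $\rho$ is attached at a general point of a general section. Insert a contracted $\PP^1$ at the node, and attach a link to it. The new comb has $H^1(f^*T)=0$, so its nodes can be smoothed independently. Smoothing the node on the link gives a member of $Z\cdot\Sigma$. Smoothing the other two nodes gives a member of $Z_0\cdot\Sigma'$. This proves (\ref{eqattach}).

Put $[\rho]=Z-Z_0$. The operator $Z_0$ attaches a link, so it equals the class of a link, and the classes $[\rho]$ generate $G$. If a union $\rho_1\cup\rho_2$ of free curves smooths to $\rho_3$, then $[\rho_3]=[\rho_1]+[\rho_2]$. One sees this by attaching a general such union to a general member of an arbitrary $\Sigma$.

For any comb or tree $C$, attach free curves $\rho_i$ which make it good, and put
\[
[C]=[C\cup\textstyle\bigcup\rho_i]-\sum[\rho_i].
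\]
Two choices with disjoint attaching points give the same value, as one sees by making both at once. Any two choices can be compared with a third one disjoint from both. The function is locally constant, because the $\rho_i$ deform with $C$ and goodness is open. For 2), we may assume that $D$ is good with respect to its attaching point, and then deform it to a free curve, for which 2) is clear.

For 3), first make both sections $\Delta$-good. Their components then satisfy an equality $Z_1\cdots Z_s\cdot\Sigma=Z'_1\cdots Z'_{s'}\cdot\Sigma'$. We may assume that one of the attached very free curves on each comb passes through a general point of $\X_U$. Along these curves we attach the links and the members of the $Z_i$ and $Z'_j$. \cqfd

\section{Sections with prescribed behaviour at the singular fibres}
We prove here the following result, in which $V_0$ is as in Lemma \ref{lelinks}.

\begin{theo}\label{theoconn} Assume that $k=\overline{\mathbb{F}}_p$ or that $S$ is empty. Let $x_b$ be a formal section of $\X$ at $b$, for each $b\in S$.

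1) The model $\X$ has a section.

2) If $x_b\in V_0(K_b)$ for all $b\in S$, then all sections close enough to the $x_b$ have the same class in $\Pi/G$.
\end{theo}

We will degenerate a multisection until a section splits off. In the limit, the conditions over $S$ may be lost, so we first explain how to restore them. The Newton approximation used for this is in the spirit of \cite{drinfeld}.

Let $\OO$ be a power series ring over an algebraically closed field $k'\supset k$, with maximal ideal $\m$. Let $\OO_B^\flat$ be the local ring of $B_\OO$ at the generic point of the closed fibre. For $b\in B(k')$ with uniformizer $t$, put $\Lambda=\OO[[t]]$, and let $\Lambda^\flat$ be its localization at $\m\Lambda$. Fix $\sigma_0\in V(k'(B))$. A {\it germ} at $b$ is a point $\tau\in V(\Lambda^\flat)$ reducing to $\sigma_0$. It is {\it regular} at a prime $\mathfrak{p}\subset\OO$ if it extends to a morphism ${\rm Spec}\,\Lambda_{(t,\mathfrak{p})}\rightarrow\X$.

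Choose a standard affine chart of $\PP^n$ containing $\sigma_0$, with coordinates $\xi_1,\ldots,\xi_n$. Choose \'etale coordinates $u=(u_1,\ldots,u_d)$ on a neighbourhood of $\sigma_0$ in $V$. At a germ $\tau$ we have Taylor expansions
\[
\xi_i=\xi_i(\tau)+\sum_{|I|\geq1}c_{i,I}\,(u-u(\tau))^I,\qquad c_{i,I}\in\Lambda^\flat.
\]
By Eisenstein's lemma on the denominators of implicit functions, there is $P\in\Lambda\setminus\m\Lambda$ such that $P^{|I|}c_{i,I}\in t\Lambda$ for all $i$ and $I$. We call such a $P$ a {\it modulus} for $\tau$.

A germ $\sigma$ is {\it $P$-close} to $\tau$ if $u(\sigma)-u(\tau)\in P\Lambda^d$. The difference then lies in $P\m\Lambda^d$. The expansions therefore converge, and give
\begin{equation}\label{eqclose}
\xi_i(\sigma)-\xi_i(\tau)\in t\Lambda.
\end{equation}
So $\sigma$ is the transform of $\tau$ by a matrix in ${\rm GL}_{n+1}(\Lambda)$ congruent to $1$ modulo $t$. In particular, $\sigma$ is regular wherever $\tau$ is.

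A {\it datum} $\tau$ over $\OO$ consists of $\sigma_0$ and of germs $\tau_b$, $b\in S$, regular at the prime $(0)$. A {\it patch} for $\tau$ is a point $\sigma\in V(\OO^\flat_B)$ which reduces to $\sigma_0$ and is close to each $\tau_b$, for some choice of coordinates and moduli. A patch defines a section of $\X$ over ${\rm Frac}\,\OO$, hence a class in $\Pi/G$.

\begin{prop}\label{proppatch} Every datum $\tau$ has a patch, and all its patches have the same class $c(\tau)\in\Pi/G$. Let $h:\OO\rightarrow\OO_1$ be a local $k$-homomorphism of such rings, compatible with coefficient fields. If the $\tau_b$ are regular at ${\rm Ker}\,h$, then $c(h\tau)=c(\tau)$.
\end{prop}
{\bf Proof.} For $h$ as in the statement, a patch $\sigma$ gives a patch $h\sigma$ for $h\tau$. By regularity, the section $\sigma$ specializes at ${\rm Ker}\,h$ to a comb whose trees lie over $U$ and whose handle gives $h\sigma$. Hence
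\begin{equation}\label{eqspec}
[\sigma]=[h\sigma]\quad\mbox{in }\Pi/G.
\end{equation}
It remains to prove the first sentence.

{\it Existence.} More generally, let germs $\tau_b$ and moduli $P_b$ be given at the points of a finite set $E\supset S$. Let $\mathcal{T}$ be the vector bundle on $B_{k'}$ which equals $\sigma_0^*T$ off $E$, and whose sections $\theta$ at $b\in E$ are defined by $du(\theta)\in\overline{P_b}\,k'[[t]]^d$. As in c), attach very free curves to $\sigma_0$, at points $b_i\notin E$, so that the classes $e_i$ of the nodes span $H^1(\mathcal{T})$. We call these curves teeth.

Let $A$ be an Artinian local $\OO$-algebra with residue field $k'$, and let the $\lambda_i$ lie in its maximal ideal. Let $C_\lambda\rightarrow B_A$ be given near $b_i$ by the equation $t_iw=\lambda_i$ in $B_A\times\PP^1$, and be an isomorphism elsewhere. An {\it admissible deformation} is a pair $(\lambda,f)$, where $f:C_\lambda\setminus E\rightarrow\X$ is a $B$-morphism deforming $\sigma_0$ with its teeth, such that
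\[
u(f)-u(\tau_b)\in P_bA[[t]]^d\quad\mbox{for all }b\in E.
\]
This makes sense because $P_b$ is invertible in $A((t))$.

Consider a small extension of $A$, and choose lifts of the $\lambda_i$. Admissible lifts of $f$ exist locally. Near $b\in E$, lift $u(f)$ arbitrarily; the error lies in $(k'((t))/\overline{P_b}k'[[t]])^d$ and can be corrected by rational functions. The local lifts form a torsor under the bundle equal to $\mathcal{T}$ on the handle and to $f^*T$ on the teeth. As the teeth are free, the obstruction lies in $H^1(\mathcal{T})$. Changing the lift of $\lambda_i$ changes it by the corresponding multiple of $e_i$, so it can be made zero.

The functor of admissible deformations is thus formally smooth. It commutes with fibre products along surjections and has a finite dimensional tangent space. It is therefore pro-represented by a power series ring $\OO[[z]]$ in finitely many variables.

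By (\ref{eqclose}), the functions $\xi_i(f)$ of the universal deformation have near each $b\in E$ a common denominator, which we may take to be a Weierstrass polynomial. So $f^*\OO(1)$ and its $n+1$ coordinate sections extend over the proper formal curve $C_\lambda$. They are algebraic by Grothendieck's existence theorem. We obtain a patch over $\OO[[z]]$, which we call universal. Setting $z=0$ gives a patch over $\OO$.

{\it Uniqueness.} Given two choices of coordinates and moduli, a patch for sufficiently divisible moduli is a patch for both, by Eisenstein's lemma. We may thus fix one choice. Let $\sigma$ and $\sigma'$ be two patches. Choose $E\supset S$ such that both are morphisms along the closed fibre outside $E$.

Over $\OO_2=\OO\widehat\otimes_{k'}\OO$, take the germs $\tau_b\otimes1$ on $S$ and the germs of $1\otimes\sigma$ on $E\setminus S$, with moduli coming from the respective factors. Choose one set of teeth which suffices for these germs, for the analogous ones made from $\sigma'$, and for the original datum on $S$. Let $\tilde\sigma$ be the universal patch over $\OO_2[[z]]$.

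Deform the teeth along $\sigma$, with $\lambda=0$. This is an admissible deformation over $\OO$, viewed as an $\OO_2$-algebra by multiplication. So $\sigma$ is a specialization of $\tilde\sigma$.

On the other hand, reduce $\tilde\sigma$ modulo the maximal ideal of the second factor. The result is close to the constant germs $\sigma_0$ on $E\setminus S$, so it extends across these points by (\ref{eqclose}). It is then an admissible deformation for the original datum, hence is induced from the universal patch for that datum.

All the homomorphisms used are $\OO$-algebra maps between power series rings over $\OO$. Their kernels meet $\OO$ in $(0)$, so (\ref{eqspec}) applies. Thus $\sigma$ has the class of the universal patch for the original datum with the chosen teeth. The same holds for $\sigma'$. \cqfd

We now construct the degeneration. Let $\nu:B'\rightarrow B$ be a connected separable cover of degree $e$, \'etale over $S$. Let $U_0\subset U$ be a dense open set over which $\nu$ is \'etale. A general pencil in a sufficiently ample line bundle maps $B'$ birationally onto a curve $\Gamma\subset B\times\PP^1$ whose only singularities are nodes lying over $U_0$. Indeed, a triple point or a tangency over a given point of $U_0$ imposes two conditions, and there are only finitely many other fibres.

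We have $\Gamma\in|M\boxtimes\OO(e)|$ with $M$ base point free. Choose a general point $0\in\PP^1$ and a general $\Gamma''\in|M\boxtimes\OO(e-1)|$, and put
\[
\Gamma_\infty=B\times\{0\}+\Gamma''.
\]
Then $\Gamma_\infty$ avoids the nodes of $\Gamma$, and $\Gamma''$ avoids $S\times\{0\}$. The generic member of the pencil spanned by $\Gamma$ and $\Gamma_\infty$ is smooth, geometrically connected and \'etale over $S$. Let $\Omega$ be an algebraic closure of the completed function field of the pencil at $\Gamma_\infty$, and let $\Gamma_\Omega$ be the corresponding curve.

A $B$-morphism $\tau:\Gamma_\Omega\rightarrow\X$ is defined over the fraction field of a ring $R=k[[\varpi]]\subset\Omega$. The pencil gives a family $\Gamma_R$, which is \'etale over $B_R$ at the generic point of $B\times\{0\}$ and along $S\times\{0\}$. Restricting $\tau$ at these points yields a datum over $R$. Its class $c(\tau)\in\Pi/G$ does not depend on $R$, by Proposition \ref{proppatch}. If $\tau$ is the pull-back of a section $\sigma$ of $\X$, then $\sigma$ is itself a patch, and $c(\tau)=[\sigma]$.

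\begin{lemm}\label{leconst} In a connected family of combs of $\X\times_B\Gamma_\Omega$ over $\Gamma_\Omega$, the class $c$ of the handle is constant.
\end{lemm}
{\bf Proof.} It suffices to compare two members of a family parameterized by a smooth connected curve. Enlarge $R$ so that the family and these two points are defined over its fraction field. Let $\mathcal{Z}$ be a regular projective $R$-model of the completed parameter curve, whose reduced special fibre has simple normal crossings. This special fibre is connected.

The generic handle gives a rational map $\tau:\Gamma_R\times_R\mathcal{Z}\dashrightarrow\overline\X$. After blowing up $\mathcal{Z}$, the closure of its graph is flat over $\mathcal{Z}$. By Zariski's main theorem, $\tau$ is then defined at the generic point of $B\times\{0\}\times\{y\}$ for every point $y$ of the special fibre. For $y$ closed we get a datum over $\widehat\OO_{\mathcal{Z},y}$, with a class $c(y)$. If $y$ is the specialization of one of our two points, Proposition \ref{proppatch} shows that $c(y)$ is the class of the corresponding handle. So it suffices to prove that $c(y)=c(y')$ when $y$ and $y'$ lie on one component $Y$ of the special fibre.

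Choose functions $a$, $s$ such that $s$ is an equation of $Y$ and $a$ is an \'etale coordinate on $Y$, both at $y$ and at $y'$. The completed local ring at the generic point of $Y$ is $k(Y)[[s]]$, with coefficient field containing $k(a)$. Let $c(Y)$ be the class of the datum over $\overline{k(Y)}[[s]]$. We show that $c(y)=c(Y)$; the same argument applies to $y'$.

We may assume that $\OO=\widehat\OO_{\mathcal{Z},y}=k[[a,s]]$. Put $\OO_1=\OO/(s)$, and let $\sigma_1$ be the restriction of $\tau$ to $B\times\{0\}\times{\rm Spec}\,\OO_1$. It is a morphism along the closed fibre outside a finite set $E\supset S$. Over $\OO\widehat\otimes_k\OO_1$, take the germs $\tau_b\otimes1$ on $S$ and the germs of $1\otimes\sigma_1$ on $E\setminus S$. Let $\tilde\sigma$ be a universal patch for them, defined over a ring $\OO_3$. Its class is $c(y)$.

As in the previous proof, some $\OO$-algebra map $\OO_3\rightarrow\OO_1$ carries $\tilde\sigma$ to $\sigma_1$. Write $\OO_3=\OO[[s']]$, where the variables $s'$ lie in the kernel of this map. Now extend scalars by the injection
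\[
\OO_3\hookrightarrow\overline{k((a))}[[s,s']].
\]
The reduction of $\tilde\sigma$ becomes $\sigma_1$, the moduli remain moduli, and the congruences persist. So $\tilde\sigma$ becomes a patch for an extension of the datum at the generic point of $Y$. Its class is therefore $c(Y)$. \cqfd

{\bf Proof of Theorem \ref{theoconn}.} We use the following fact. Let $H$ be smooth and geometrically irreducible over $K$, and let $\Omega_b\subset H(K_b)$, $b\in S$, be nonempty open sets. Then $H$ has a point over a finite separable extension of $K$, totally split above $S$, which lies in $\Omega_b$ at all places above $b$. This is clear if $S$ is empty. If $k=\overline{\mathbb{F}}_p$, it follows from Moret-Bailly's theorem \cite[Th\'eor\`eme 1.3]{moretbailly}, which is the same statement over a global field. Indeed, each $\Omega_b$ contains a point algebraic over $K$, so we may descend to a finite field of constants.

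We also use the following lifting procedure. Given $B'$ and $\Gamma$ as above, let $\Delta\subset B'$ be a nonempty finite set containing the preimages of the nodes. Let $\widehat\Gamma$ be the curve obtained from $B'$ by joining the two points above each node with a $\PP^1$, which we call a bridge. After a ramified base change and a blow-up of the nodes, $\widehat\Gamma$ is the special fibre of a nodal model of the generic member of the pencil. We take this model over a henselian discrete valuation ring $R_0$ algebraic over the pencil, and embed ${\rm Frac}\,R_0$ in $\Omega$.

Take a $\Delta$-good comb of $\X'=\X\times_BB'$, and extend it to the bridges by free maps, possibly with further free curves attached. The $H^1$ of the pull-back of $T$ to this curve is a quotient of the group $H^1(f^*T(-\Delta))$ of the comb. Hence the stack of combs over the nodal model is smooth over $R_0$ at this point.

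1) Apply the above fact to $H=V$. We get a cover $B'$, \'etale over $S$, and a section of $\X'$. Make it $\Delta$-good, and map each bridge to a very free curve through the two required points. Lifting gives a comb over $\Gamma_\Omega$. Its handle has a patch by Proposition \ref{proppatch}. So the scheme of sections of $\X$ is nonempty.

2) Choose $w_b\in W(K_b)$ with $w_b(0)=x_b$. After rescaling the coordinate of $\PP^1$ by a high power of $t$, the map $w_b$ extends to $\mathbb{A}^1_{k[[t]]}\rightarrow\X$, with constant reduction. The same holds for all maps in a neighbourhood $\Omega_b\subset W(K_b)$ of $w_b$. By smoothness, the image of $\Omega_b$ under $w\mapsto(w(0),w(1))$ contains a product $O_b\times O'_b$ of nonempty open sets, with $x_b\in O_b$.

Choose models $\X_1$ and $\X_2$ mapping to $\X$, whose local sections lie in the $O_b$ and in the $O'_b$ respectively, with $\X_1$ centred at the $x_b$. Both have sections, by 1). It suffices to show that any section $\sigma_1$ of $\X_1$ and any section $\sigma_2$ of $\X_2$ have the same class in $\Pi/G$.

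By attaching curves and deforming inside $\X_1$ and $\X_2$, we may assume that they are general good sections. Then $\sigma_1$ and $\sigma_2$ lie in the image of $w\mapsto w(0)$, and the fibre $H$ of $W$ over $(\sigma_1,\sigma_2)$ is geometrically irreducible. It meets every $\Omega_b$. We thus get a cover $\nu:B'\rightarrow B$, \'etale over $S$, and a point $w\in H(k(B'))$ lying in the $\Omega_b$.

This point defines a rational map $B'\times\mathbb{A}^1\dashrightarrow\X'$. It is a morphism along $\nu^{-1}(S)\times\mathbb{A}^1$, and restricts to $\sigma_1\nu$ at $0$ and to $\sigma_2\nu$ at $1$. These two sections of $\X'$ therefore have the same class modulo trees.

Choose $U_0$ such that, for $b\in U_0$, links start from $\sigma_1(b)$ and $\sigma_2(b)$, and Lemma \ref{lelinks}, 1) holds for the links in $\X_b$. Form $\Gamma$ and $\Delta$. By Proposition \ref{propclass}, 3), the $\sigma_i\nu$ are the handles of $\Delta$-good combs $C_i$ in one component $\Sigma$, whose trees have free components. Extend $C_i$ to the bridges by constant maps, and attach a link to each bridge. Call the result $\widehat C_i$.

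Smoothing each bridge with its link deforms $\widehat C_i$ to a general member of $\Sigma$ with links as bridges. Such curves form an irreducible family, since evaluation on $\Delta$ is dominant on $\Sigma$. So $\widehat C_1$ and $\widehat C_2$ lie in one irreducible component of the special fibre of a stack smooth over $R_0$. Their lifts to $R_0$ then lie in one component of the geometric generic fibre.

The handle of $\widehat C_i$ is the pull-back of $\sigma_i$, and its trees have free components. So it has a lift whose handle is again the pull-back of $\sigma_i$. Lemma \ref{leconst} now gives $[\sigma_1]=[\sigma_2]$ in $\Pi/G$. \cqfd

\section{Rational curves and algebraic equivalence}\label{secalg}
An algebraic equivalence between rational curves may pass through curves of higher genus, and these cannot be attached to a section and smoothed. The next result removes this difficulty. It is a genus $0$ counterpart, for SRC varieties, of the main theorem of \cite{kollartian}.

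\begin{prop}\label{propalg} Let $X$ be smooth, projective and SRC over an algebraically closed field. Let $\phi$ be a function on trees in $X$, with values in an abelian group, which is locally constant and additive under gluing. Then $\phi$ is induced by a unique homomorphism on $A_1(X)$.
\end{prop}
{\bf Proof.} Uniqueness holds because rational curves generate $CH_1(X)$ (cf. \cite{tianzong}). Note that $\phi$ vanishes on constant maps. It depends only on the cycle of a tree, since a cover $\PP^1\rightarrow\PP^1$ of degree $e$ degenerates to a tree of $e$ isomorphisms.

Let $C$ be a smooth projective curve over an algebraically closed extension of the ground field. An {\it extension of $\phi$ to $C$} is a locally constant function on the combs of $X\times C\rightarrow C$ which vanishes on constant sections and increases by $\phi(D)$ when a tree $D$ is attached. By Theorem \ref{theoconn} with $S$ empty and Proposition \ref{propclass}, 3), there is at most one extension. For $C=\PP^1$ it is $\phi$ itself.

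We will use the following observation twice. Let $\mathcal{C}$ be a nodal curve over a discrete valuation ring, with smooth generic fibre. Suppose that $\phi$ extends to the normalized components $C_i$ of the special fibre. A comb over the geometric generic fibre has a limit, whose normalized components are the $C_i$ and some rational curves. Let $\Phi$ be the sum of the values of $\phi$ on these components. {\it Then $\Phi$ is constant on connected families of combs.}

Indeed, by properness of the spaces of stable maps and Zariski's connectedness theorem, the limits lie in a connected family of maps of the same kind. Any one-parameter specialization within this family splits, after normalizing its generic member, into families of combs over the $C_i$ and families of trees.

{\it Step 1: $\phi$ extends to every $C$.} Define the weight of a comb with constant handle as the sum of $\phi$ over its trees. We claim that two good combs with constant handles which lie in the same component have the same weight.

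By irreducibility of $\overline{M}_{g,3}$, the curve $C$ is a fibre of a nodal family over a smooth connected curve, in which another fibre has only rational components. At good combs the stack of combs is smooth over the base of this family. Our two combs thus lift, with constant handles and the same trees, to a single component of the geometric generic fibre. Apply the observation at the fibre with rational components. For a comb with constant handle $\Phi$ is the weight, so the claim follows.

Now $G$ acts transitively on the set $\Pi$ attached to $X\times C$, by Theorem \ref{theoconn}. Fix a good comb $C_0$ whose handle is a general constant. Give to the element $[C_0]+\sum n_iZ_i$ of $\Pi$ the value
\[
{\rm weight}(C_0)+\sum n_i\big(\phi(Z_i)+\phi(W)\big).
\]
By (\ref{eqloc}) and the claim, this is well defined. It gives the required extension.

{\it Step 2: invariance under degeneration.} The observation now applies to every $\mathcal{C}$. Let $f:\mathcal{C}\rightarrow X$ be a morphism, with geometric generic fibre $f_\eta$. There are unions of trees $D$ and $D'$ such that $f_\eta\cup D$ lies in the same component as a constant map with $D'$ attached. Then $\phi(f_\eta)+\phi(D)=\phi(D')$. By the observation, also $\Phi(f_\eta)+\phi(D)=\phi(D')$. So $\phi(f_\eta)$ is the sum of $\phi$ over the components of the special fibre.

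{\it Step 3: passage to cycles.} Let $\nu:C'\rightarrow C$ be finite of degree $e$. Pulling back a one-parameter family of combs gives, after semistable reduction, a family of combs over $C'$. The cycles of the trees in $X$ are multiplied by $e$. So $f\cup D\mapsto\phi(f\nu)+e\phi(D)$ is an extension of $e\phi$ to $C$. By uniqueness, $\phi(f\nu)=e\phi(f)$.

Hence $\phi$ comes from a homomorphism on the group of $1$-cycles of $X$. By semistable reduction, algebraic equivalence is generated by differences of fibres in families of nodal curves mapping to $X$, with smooth generic fibre. Step 2 shows that $\phi$ kills these differences. \cqfd

\section{Consequences over global function fields}
We return to the notation of the introduction. Put $A=A_1(V_{\overline K})$ and $\mathfrak{g}={\rm Gal}(K^s/K)$. Cohomology with coefficients in $\mu_n$ is flat cohomology.

We first recall the structure of $A$. By \cite{blochsrinivas}, a multiple $N_0\Delta_V$ of the diagonal of $V_{\overline K}$ is rationally equivalent to $N_0(V\times x)$ plus a cycle supported on $D\times V$, with $D$ a divisor. Letting it act on curves in general position gives
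\[
N_0\beta=\sum_j(\beta\cdot D_j)\gamma_j\quad\mbox{for all }\beta\in A,
\]
with fixed divisors $D_j$ and fixed $\gamma_j\in A$. So the torsion of $A$ is the group of numerically trivial classes, and it is killed by $N_0$. For $l\in\LL$ its $l$-primary part is finite, by Theorem \ref{theoTX}, 1) or by $(H_p)$.

Let $A'$ be the quotient of $A$ by its torsion prime to $\LL$. It is finitely generated, and $\mathfrak{g}$ acts on it through a finite quotient. Choose characters $a_i:A'_{\mathfrak{g}}\rightarrow\ZZ/n_i$, $1\leq i\leq s$, of the coinvariants, with each $n_i$ a power of a prime in $\LL$, which together are injective on the $\LL$-primary torsion of $A'_{\mathfrak{g}}$.

\begin{lemm}\label{lebrauer} There are classes $\alpha_i\in H^2(V,\mu_{n_i})$ whose degree on curves of $V_{\overline K}$ is $a_i$.
\end{lemm}
{\bf Proof.} Put $n=n_i$. If $p\nmid n$, then $a_i$ is an invariant element of $H^2(V_{K^s},\mu_n)$ by Theorem \ref{theoTX}, 1). It comes from $H^2(V,\mu_n)$ by the Hochschild--Serre spectral sequence, because $V_{K^s}$ is simply connected (cf. \cite{kollarpi}) and ${\rm cd}\,K=2$.

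Suppose that $n$ is a power of $p$. We have $H^1(V,\OO_V)=0$ by \cite{gounelas}, so $\Pic\,V_{K^s}=\Pic\,V_{\overline K}$ is finitely generated. It is torsion free, by simple connectedness and the vanishing of $H^0(V,\Omega^1_V)$. By $(H_p)$, the character $a_i$ is an invariant element of $(\Pic\,V_{K^s})/n\subset H^2(V_{K^s},\mu_n)$. It descends to $V$ because ${\rm cd}_p\,K\leq1$. \cqfd

We also write $\alpha_i$ for the image of this class in $\Br\,V$. Theorem \ref{theopoints} is contained in the following statement.

\begin{prop}\label{proppoints} The conclusion of Theorem \ref{theopoints} holds for every $(x_v)$ such that $\sum_v{\rm inv}_v\,\alpha_i(x_v)=0$ for $1\leq i\leq s$.
\end{prop}
{\bf Proof.} Enlarge $S$ so that $V$ has a smooth projective model $\X_U$ with SRC fibres over $U=B\setminus S$, and so that the $\alpha_i$ extend to $\Br\,\X_U$. Then $\alpha_i(x_v)=0$ for $v\notin S$. Choose $W$ and $V_0$ over $K$ as in Lemma \ref{lelinks}. Evaluation of Brauer classes is locally constant, so we may assume that $x_v\in V_0(K_v)$ for $v\in S$.

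By the hypothesis and class field theory, some element of $H^2(K,\mu_{n_i})$ has the local components $\alpha_i(x_v)$. It is unramified on $U$. Subtracting it, we may assume that $\alpha_i(x_v)=0$ for all $v$.

{\it Extension of the classes.} For $v\in S$, the Brauer class $\alpha_i$ vanishes on an \'etale neighbourhood of $x_v$ to which $x_v$ lifts. This neighbourhood has an analytic section over a small polydisc around $x_v$. Construct a model $\X$ over $B$ by blowing up along the $x_v$, as in Section \ref{seccombs}. We blow up so often that the local sections lie in these polydiscs and agree with $x_v$ to order $N$.

The completion of $K(V)$ along the fibre $\X_v$ then defines a point of the polydisc. So it splits $\alpha_i$, and $\alpha_i$ is unramified along $\X_v$. On a regular integral scheme, a Brauer class unramified in codimension $1$ extends \cite{cesnavicius}. Since $\Pic\,\X\rightarrow\Pic\,V$ is surjective, the Kummer sequence gives classes
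\[
\tilde\alpha_i\in H^2(\X,\mu_{n_i})
\]
extending the $\alpha_i$. They are defined over $\mathbb{F}_q$.

{\it The obstruction.} Form $\mathcal{S}$, $\Pi$ and $G$ for the model $\X\otimes\overline{\mathbb{F}}_q$. The Frobenius $F$ acts on them with finite orbits. A tree in $V_{\overline K}$ has a class in $G$. By Proposition \ref{propalg}, this gives a $\mathfrak{g}$-equivariant homomorphism $A\rightarrow G$, which we write $\beta\mapsto[\beta]$. It is surjective, as every $Z\in\mathcal{R}$ dominates $U$.

By Theorem \ref{theoconn}, 1), applied to a smaller model, there is a section $\sigma$ over $\overline{\mathbb{F}}_q$ as close as we like to the $x_v$. Its conjugate $F\sigma$ is equally close. By Theorem \ref{theoconn}, 2), we get
\begin{equation}\label{eqfrob}
F[\sigma]=[\sigma]+[\beta]\quad\mbox{for some }\beta\in A.
\end{equation}

The degree of $\tilde\alpha_i$ on proper curves is constant in families. Indeed, on a regular proper curve over a complete discrete valuation ring with algebraically closed residue field, the Brauer group vanishes \cite[Th\'eor\`eme 3.1]{grothendieck}, so the class comes from a line bundle. This degree thus defines an $F$-invariant function $\Pi\rightarrow\ZZ/n_i$, which increases by $a_i(\beta)$ under the action of $[\beta]$. By (\ref{eqfrob}), $a_i(\beta)=0$.

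The same argument shows that $\beta$ has degree $0$ on every line bundle of $V$. Every invariant homomorphism $A\rightarrow\ZZ$ has a nonzero multiple given by such a line bundle. So the image of $\beta$ in $A'_{\mathfrak{g}}$ is torsion. By the choice of the $a_i$, its order is prime to $\LL$. The image of $\beta$ in $A_{\mathfrak{g}}$ then also has finite order prime to $\LL$.

{\it Descent.} By (\ref{eqfrob}), the $G$-orbit of $[\sigma]$ is stable under $F$. It is a torsor under a quotient $M$ of $G$. Its class in $H^1(\widehat\ZZ,M)\subset M/(F-1)M$ is the image of $\beta$, so it has order prime to $\LL$. This class is inflated from a cyclic group of order $rr'$, where $r$ is prime to $\LL$ and all prime factors of $r'$ lie in $\LL$. Its restriction to $r\widehat\ZZ$ is killed by $r'$, hence is zero. So $F^r$ has a fixed point in $\Pi$.

Apply to this fixed point a large product of operators $Z$, chosen to be invariant under $F$. We get an element $\Sigma\in\mathcal{S}$ whose image in $\Pi$ is fixed by $F^r$. By (\ref{eqloc}), after applying another such product we have $F^r\Sigma=\Sigma$ in $\mathcal{S}$. So $\Sigma$ is a geometrically irreducible variety over $\mathbb{F}_{q^r}$ parameterizing sections of $\X$. By the Lang--Weil estimates, it has an $\mathbb{F}_{q^m}$-point for every large multiple $m$ of $r$. \cqfd

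{\bf Proof of Theorem \ref{theocycles}.} Orthogonality to the $l$-primary part of $\Br\,K$, for one $l\in\LL$, shows that all the $z_v$ have the same degree. Choose $S$ as in the previous proof, nonempty and so large that $V(K_v)\neq\emptyset$ for $v\notin S$. For $v\notin S$ the variety $V$ has good SRC reduction, so the degree is injective on $CH_0(V_{K_v})$ by the theorem of Koll\'ar and Szab\'o \cite{kollarszabo}.

Fix a closed point $P$ of $V$, and let $v\in S$. Since $[K_v:K_v^p]=p$, every finite extension of $K_v$ is simple. By \cite{altmankleiman}, the supports of $z_v$ and $P$ therefore lie on a smooth geometrically connected curve in $V_{K_v}$. By Riemann--Roch and Bertini, there is an integer $e$ such that, for all $v\in S$, the class $z'_v=z_v+eP$ is represented by a point of $V$ with values in a finite \'etale $K_v$-algebra $L_v$. These algebras have the same degree.

Let $K'/K$ be the finite Galois extension through which $\mathfrak{g}$ acts on $A'$. By weak approximation and Krasner's lemma, there is a separable extension $L/K$ with $L\otimes K_v\cong L_v$ for $v\in S$, which is totally ramified at some place outside $S$ unramified in $K'$. Then $L\cap K'=K$. So $A'$ has the same coinvariants over $L$ as over $K$, and Proposition \ref{proppoints} applies to $V_L$ with the restrictions of the $\alpha_i$.

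We have points $x_w\in V(L_w)$ at the places $w$ above $S$. Choose arbitrary points at the other places, where the $\alpha_i$ evaluate to zero. Then
\[
\sum_w{\rm inv}_w\,\alpha_i(x_w)=\sum_v{\rm inv}_v\,\alpha_i(z'_v)=0.
\]

For $w$ above $S$, there is a very free curve $f$ over $L_w$ with $f(0)=x_w$, by \cite{kollarlocal}. Evaluation at $0$ and $1$ is smooth at $f$, so it has an analytic section over a polydisc. Hence there is a ball around $x_w$ whose points, over any finite extension of $L_w$, are joined to $f(1)$ by a rational curve. These points are rationally equivalent to $x_w$.

Proposition \ref{proppoints} gives an integer $r$ prime to $\LL$ and, for every large multiple $m$ of $r$, a point of $V(L_m)$ lying in these balls. Here $L_m$ is the constant extension of $L$ of degree $m$. The push-forward $y_m\in CH_0(V)$ of this point equals $mz'_v$ for $v\in S$. For $v\notin S$ it has the same degree as $m(z_v+eP)$, so it equals this class as well. We take $z=y_{m+r}-y_m-reP$. \cqfd

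{\bf Proof of Corollary \ref{coro}.} 1) Apply Theorem \ref{theocycles} with $\LL=\{l\}$, and multiply $z$ by an inverse of $r$ modulo $l^\nu$. This gives the first assertion. The second is the case where $\LL$ consists of all primes other than $p$.

2) Under $(H_p)$ we may take for $\LL$ the set of all primes, and then $r=1$. Suppose now that $V_{\overline K}$ lifts, with geometric generic fibre $Y$ as in the statement. By the comb argument of \cite[\S2]{voisin}, every curve in $V_{\overline K}$ is algebraically equivalent to a difference of sums of curves which lift. So the first map in
\[
A_1(Y)\rightarrow A\rightarrow\Hom(\Pic\,V_{\overline K},\ZZ)\rightarrow\Hom(\Pic\,Y,\ZZ)
\]
is surjective. After tensoring with $\ZZ_{(p)}$, the composite is bijective, by Theorem \ref{theoTX}, 1) and the hypothesis on $H^3$. The first map is then bijective as well. The second is therefore split injective with finite cokernel, hence bijective. This is $(H_p)$. Finally, smooth complete intersections lift to characteristic $0$, and their integral cohomology there is torsion free. \cqfd

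\begin{rema}{\rm Sections \ref{seccombs}--\ref{secalg} treat all primes alike. Condition $(H_p)$ is used only for the finiteness of the $p$-primary torsion of $A$ and in Lemma \ref{lebrauer}. Conjecture \ref{conjE} would thus follow for all SRC varieties from these two statements about $1$-cycles.}
\end{rema}

\end{document}
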